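# Hodge polygon inequalities define reduced schemes

Claude

*Autonomous unpublished manuscript*

### Flatness of ramified symplectic local models, and the Finkelberg–Mirković conjecture in type C

**Abstract.** We prove that inequalities between Hodge polygons, imposed as conditions on exterior powers, cut out reduced subschemes of the affine flag varieties of $\mathrm{SL}_N$ and $\mathrm{Sp}_N$ in every characteristic. This proves the conjecture of Pappas and Rapoport that the Rapoport–Zink local model of $\mathrm{Res}_{F/F_0}\mathrm{GSp}_{2n}$ is flat, for all ramification, residue characteristics and parahoric levels. It also proves the Finkelberg–Mirković reducedness conjecture in type C, the last open type. Finally, it shows that a polynomial form of the Bijakowski–Marrama inequality defines the flat local model of $\mathrm{Res}_{F/F_0}\mathrm{GL}_N$ for every signature.

## 1. Introduction

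Let $H$ be a $p$-divisible group with an action of a ramified ring of integers $\mathcal O_F$. Bijakowski–Hernandez [BH] and Bijakowski–Marrama [BM] constrain the action of a uniformiser on $\omega_H$: its Hodge polygon and its integral Hodge polygon lie below the Pappas–Rapoport polygon. These are statements over fields and valuation rings. Behind them is a question going back to Rapoport and Zink [RZ]: which conditions, imposed over an arbitrary base, define a *flat* moduli space? We answer it for linear and symplectic groups.

### Notation

Let $N\ge2$, and let $R$ be an algebra over a field $k$. A *lattice* is a finitely generated projective $R[[t]]$-submodule $L\subset R((t))^N$ with $L[1/t]=R((t))^N$. Let $\varepsilon_1,\dots,\varepsilon_N$ be the standard basis, and put
$$\xi_{i+mN}=t^{-m-1}\varepsilon_i,\qquad \Lambda_a=\langle \xi_{a-N+1},\dots,\xi_a\rangle_{R[[t]]}\quad(a\in\mathbb Z).$$

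In the symplectic case $N=2n$, and we use the antidiagonal alternating form with $\{\varepsilon_i,\varepsilon_{N+1-i}\}=1$ for $i\le n$. The dual lattice $\Lambda_a^\vee$ is then $\Lambda_{-a}$.

A *type* is a nonempty set $J\subset\mathbb Z$ with $J+N=J$. In the symplectic case we also require $J=-J$.

Let $F_0$ be a complete discretely valued field with perfect residue field. Let $F/F_0$ be separable and totally ramified of degree $e$, with uniformiser $\pi$. Define $\Lambda_a^F\subset F^N$ as above, with $\pi$ in place of $t$.

A *filtration of type $J$* over an $\mathcal O_{F_0}$-algebra $R$ is a family of $\mathcal O_F\otimes R$-submodules $\mathcal F_b\subset\Lambda_b^F\otimes_{\mathcal O_{F_0}}R$, for $b\in J$, whose quotients $Q_b$ are locally free over $R$. It must be compatible with the transition maps and with the isomorphisms $\pi:\Lambda_b^F\to\Lambda_{b-N}^F$.

### The symplectic flatness conjecture

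Let $\delta$ generate the inverse different of $F/F_0$. Let $M_J^{\rm Sp}$ classify filtrations with $\operatorname{rk}Q_b=en$ and $\mathcal F_{-b}=\mathcal F_b^\perp$ for the form $\operatorname{Tr}_{F/F_0}(\delta\{\,,\})$.

**Theorem 1.** *The scheme $M_J^{\rm Sp}$ is flat over $\mathcal O_{F_0}$ and normal. Its special fibre is geometrically reduced.*

The Rapoport–Zink ("naive") local model is the closed subscheme of $M_J^{\rm Sp}$ given by Kottwitz's determinant condition. That condition holds on the generic fibre, so Theorem 1 shows that the two schemes coincide.

Flatness of this model was conjectured by Pappas and Rapoport; see [PR2] and [PRS, §2.5]. It was known for $e=1$ (Görtz [G1]) and in the Hilbert modular case $n=1$ (see Deligne–Pappas [DP]). In general only topological flatness was known (Görtz [G2]).

By the local model diagram of [RZ], it follows for odd $p$ that the Hilbert–Siegel moduli schemes with parahoric level at $p$ are flat and normal, however $p$ ramifies in the totally real field.

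### The linear case

Fix integers $0\le r_\varphi\le N$, indexed by the $e$ embeddings $\varphi$ of $F$ over $F_0$ into a sufficiently large finite extension $K$. Regard $Q_b$ as an $R[X]$-module, with $X$ acting as $\pi$. Let $M_J^{\rm GL}$ be the $\mathcal O_K$-scheme of filtrations with $\operatorname{rk}Q_b=\sum r_\varphi$ and
$$\operatorname{Fitt}_j^{R[X]}(Q_b)\subset\Big(\prod_\varphi (X-\varphi(\pi))^{\max(r_\varphi-j,\,0)}\Big)\qquad(j\ge0,\ b\in J).\tag{1}$$

**Theorem 2.** *The scheme $M_J^{\rm GL}$ is flat over $\mathcal O_K$ and normal, with geometrically reduced special fibre. It is the closure of the generic fibre in the Rapoport–Zink local model.*

To compare with [BM], take $F_0=\mathbb Q_p$ and $Q_b=\operatorname{Lie}H$ over a valuation ring. Setting $X=0$ in (1) gives
$$v\big(\operatorname{Fitt}_j(\omega_H/\pi\omega_H)\big)\ge \frac1e\sum_\varphi\max(r_\varphi-j,0),$$
with equality for $j=0$. This is their inequality $\mathrm{Hdg}^{\rm int}\le\mathrm{PR}$. Reducing (1) to the residue field instead gives the inequality $\mathrm{Hdg}\le\mathrm{PR}$ of [BH]. Thus the common refinement of the two inequalities is exactly the flat moduli problem.

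Pappas and Rapoport [PR1] showed that the naive model is usually not flat here, and studied its flat closure. Muthiah–Weekes–Yacobi [MWY] proved that the naive model is flat when the $r_\varphi$ differ by at most one. Lourenço–Richarz–Viehmann–Wedhorn [LRVW] recently described local models for very general groups by conditions of this kind. Their theorem concerns v-sheaves and gives topological flatness, but leaves the scheme structure open.

### The Finkelberg–Mirković conjecture

For $\nu\in\mathbb Z^N$ put $\nu[j]=\nu_1+\dots+\nu_j$ and $\tau_\nu=\operatorname{diag}(t^{-\nu_i})$. For nonincreasing $\nu$, write $\mathrm{Hdg}(L,L')\le\nu$ if
$$\wedge^jL\subset t^{-\nu[j]}\wedge^jL'\quad(0\le j\le N),\qquad\text{with equality for }j=N.$$

**Theorem 3.** *Over any field, the reduced Schubert variety of $\tau_\nu$ in the affine Grassmannian of $\mathrm{GL}_N$ represents the functor of lattices $L$ with $\mathrm{Hdg}(L,\Lambda_0)\le\nu$. If $\nu_i+\nu_{N+1-i}=m$ for all $i$, the Schubert variety for $\mathrm{GSp}_N$ represents the subfunctor where $L^\vee=t^mL$.*

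*In particular, all Finkelberg–Mirković Schubert schemes of types A and C are reduced.*

These schemes are defined by bounding the pole order in every representation by its largest $\nu$-weight [FM]. For the conjecture that they are reduced, see [KMW]. Kamnitzer–Muthiah–Weekes–Yacobi [KMWY] proved it for $\mathrm{SL}_N$ in characteristic zero. Besson–Hong–Yu [BHY] disproved it in every type other than A and C, and record type C as open. So the conjecture holds exactly in types A and C.

### The main theorem

Let $G=\mathrm{SL}_N$ or $\mathrm{Sp}_N$. Its affine flag variety $\mathrm{Fl}_J$ classifies increasing chains of lattices $(L_b)_{b\in J}$ such that:

- $L_{b-N}=tL_b$;
- $L_{b'}/L_b$ is locally free of rank $b'-b$ for $b<b'$;
- $\wedge^NL_b=\wedge^N\Lambda_b$ for $\mathrm{SL}_N$, and $L_b^\vee=L_{-b}$ for $\mathrm{Sp}_N$.

For $a,r\in\mathbb Z$ and $b\in J$, consider the closed condition
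$$H(a,b,r):\qquad t^r\wedge^jL_b\subset\wedge^j\Lambda_a\quad\text{for all }0\le j\le N.$$
A *Hodge scheme* is a subfunctor of $\mathrm{Fl}_J$ defined by a nonempty set of these conditions. The case $j=1$ bounds the chain, so a Hodge scheme is projective.

**Theorem 4.** *Over any field, every Hodge scheme is reduced.*

The proof moves a hypothetical nilpotent function along $\mathbb P^1$-fibrations without changing its torus weight. Moving in two opposite directions forces the weight to be zero. Far enough out, a function of weight zero is a polynomial in the coefficients of principal minors, and explicit points show that it cannot be nilpotent.

Induction along these fibrations goes back to Demazure, and our use of it on slices is in the spirit of Knutson [Kn]. Coefficients of principal minors play a central role on slices in [KWWY].

## 2. Standard facts on affine flag varieties

We may assume that $k$ is algebraically closed. The map $\mathrm{Fl}:=\mathrm{Fl}_{\mathbb Z}\to\mathrm{Fl}_J$ is smooth and surjective, so it suffices to prove Theorem 4 for $J=\mathbb Z$. For the facts in this section see [Fa], [G1], [dCHL, §3] and [BB, Ch. 8].

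Let $T$ be the diagonal torus of $G$, and let $U^+$ and $U^-$ be its upper and lower unitriangular subgroups. Let $\rho$ be the rank of $G$. The map $\lambda\mapsto(\lambda[1],\dots,\lambda[\rho])$ identifies $X_*(T)\subset\mathbb Z^N$ with $\mathbb Z^\rho$.

We have $\mathrm{Fl}=LG/I$ through $g\mapsto(g\Lambda_b)$. Here $LG(R)=G(R((t)))$, and $I(R)\subset G(R[[t]])$ consists of the matrices that are upper triangular modulo $t$.

**The affine Weyl group.** The $I$-orbits on $\mathrm{Fl}$ are indexed by the affine Weyl group $W$. Their closure order is the Bruhat order. We view $w\in W$ as a permutation of $\mathbb Z$, with a representative satisfying $\dot w\xi_a=\pm\xi_{w(a)}$. For $\mathrm{Sp}_N$, these are the permutations with $w(a+N)=w(a)+N$ and $w(1-a)=1-w(a)$.

A simple reflection $s$ exchanges $b$ and $b+1$ for all $b$ in a set $B(s)$. This set has the form $b_0+N\mathbb Z$ for $\mathrm{SL}_N$, and $\pm b_0+N\mathbb Z$ for $\mathrm{Sp}_N$. It contains no two consecutive integers. For any $b\in B(s)$, we have $ws>w$ if and only if $w(b)<w(b+1)$.

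Let $P_s\supset I$ be the corresponding parahoric group. The point $[x:y]$ of $P_s/I\cong\mathbb P^1$ is the chain
$$L_b=\Lambda_b\ \ (b\notin B(s)),\qquad L_b=\Lambda_{b-1}+R[[t]](x\xi_b\pm y\xi_{b+1})\ \ (b\in B(s)).\tag{2}$$
The linearity of (2) in $x,y$ is the special feature of types A and C that we use.

**Slices.** Let $\mathcal U(R)\subset G(R[t^{-1}])$ consist of the matrices that are lower unitriangular modulo $t^{-1}$. The root group $U_s=\mathcal U\cap P_s$ maps isomorphically onto the chart $x\ne0$ of $P_s/I$.

For $v\in W$ put $\mathcal U_v=\mathcal U\cap\dot v\,\mathcal U\dot v^{-1}$. The map
$$(I\cap\dot v\,\mathcal U\dot v^{-1})\times\mathcal U_v\longrightarrow\mathrm{Fl},\qquad(g,u)\longmapsto gu\dot vI\tag{3}$$
is an open immersion. Its first factor is an affine space, which maps onto the orbit of $v$.

The torus $T\times\mathbb G_m$ acts on $\mathcal U_v$ by conjugation and by rescaling $t$, and one of its cocharacters contracts $\mathcal U_v$ to $1$. Hence, for $u\neq1$ in $\mathcal U_v(k)$, the point $u\dot vI$ lies in the orbit of some $w>v$.

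If $vs>v$, there is an equality of group functors
$$\mathcal U_v=\mathcal U_{vs}\rtimes\dot vU_s\dot v^{-1}.\tag{4}$$
Indeed, in the basis $(\xi_a)$, the group $\mathcal U_v$ consists of the elements that are unitriangular for the partial order "$a>c$ and $v^{-1}(a)>v^{-1}(c)$". Passing to $vs$ deletes the covering relations $(v(b+1),v(b))$ for $b\in B(s)$. The matrix entries in these positions agree up to sign. They define an additive character with kernel $\mathcal U_{vs}$, split by $\dot vU_s\dot v^{-1}$.

## 3. Two operations on Hodge schemes

Over a field, the theory of elementary divisors shows that $H(a,b,r)$ means $\dim(L_b+\Lambda_a)/\Lambda_a\le r$. So $w\in W$ satisfies it exactly when
$$r_w(a,b):=\#\{c\le b:w(c)>a\}\le r.$$
Over any ring we have $\wedge^jL_{b-1}\subset\wedge^jL_b$ and $t\wedge^jL_{b+1}\subset\wedge^jL_b$. Therefore
$$H(a,b,r)\ \Longrightarrow\ H(a,b-1,r)\ \text{ and }\ H(a,b+1,r+1).\tag{5}$$

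Let $Y\subset\mathrm{Fl}$ be a Hodge scheme, with preimage $\widetilde Y\subset LG$. It is stable under $I$ and under rescaling $t$. For $v\in W$ lying in $Y$, define
$$Y_v=\{u\in\mathcal U_v:u\dot v\in\widetilde Y\},\qquad \operatorname{dep}(Y,v)=\max\{\ell(w)-\ell(v):w\in W\cap Y,\ w\ge v\}.$$
The scheme $Y_v$ is affine of finite type. By (3), it is reduced at $u$ if and only if $Y$ is reduced at $u\dot vI$.

The torus action grades $\mathcal O(Y_v)$ by a *weight* in $X^*(T)$ and a *degree* in $\mathbb Z_{\ge0}$. The ring is generated by the coefficients $u_{ii'}^{(m)}$ of $t^{-m}$ in the entries of $u$. This generator has degree $m$ and weight $\chi_i-\chi_{i'}$, where $\chi_i$ is the $i$-th diagonal entry of $T$. The nilradical $\operatorname{Nil}(Y_v)$ is a graded ideal.

**Lemma 5 (inversion).** *The inverse of $\widetilde Y$ is the preimage of a Hodge scheme $Y^{-1}$. The map $u\mapsto\dot v^{-1}u^{-1}\dot v$ is an isomorphism $Y_v\to(Y^{-1})_{v^{-1}}$, and $\operatorname{dep}(Y^{-1},v^{-1})=\operatorname{dep}(Y,v)$.*

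*Proof.* We have $\wedge^N(g\Lambda_b)=t^{-b}R[[t]]$. So, under the wedge pairing, the dual of $\wedge^j(g\Lambda_b)$ is $t^b\wedge^{N-j}(g\Lambda_b)$. Dualising the inclusion $t^r\wedge^j(g\Lambda_b)\subset\wedge^j\Lambda_a$ and applying $g^{-1}$ gives
$$t^{r+a-b}\wedge^{N-j}(g^{-1}\Lambda_a)\subset\wedge^{N-j}\Lambda_b.$$
Thus $g$ satisfies $H(a,b,r)$ if and only if $g^{-1}$ satisfies $H(b,a,r+a-b)$. The other claims follow because $\dot v^{-1}\mathcal U_v\dot v=\mathcal U_{v^{-1}}$, and inversion preserves length and the Bruhat order. ∎

For a simple reflection $s$, let $Y^s$ be the Hodge scheme defined by all conditions $H(a,b,r)$ that hold on $Y$ and have $b\notin B(s)$. There are such conditions by (5). We have $Y\subset Y^s$, and $\widetilde{Y^s}$ is stable under right multiplication by $P_s$.

**Lemma 6 (projection).** *Suppose that $v\in Y$ and $vs>v$.*

1. *We have $\operatorname{dep}(Y^s,vs)\le\operatorname{dep}(Y,v)$.*
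2. *If $\operatorname{Nil}(Y_v)$ is supported at $1$, there is a graded surjection $\operatorname{Nil}(Y^s_{vs})\to\operatorname{Nil}(Y_v)$.*

*Proof.* We first show that
$$w\in Y^s\text{ and }ws>w\quad\Longrightarrow\quad w\in Y.\tag{6}$$
Let $H(a,b,r)$ hold on $Y$, with $b\in B(s)$. By (5), we have $r_w(a,b-1)\le r$ and $r_w(a,b+1)\le r+1$. If $w(b)\le a$, then $r_w(a,b)=r_w(a,b-1)\le r$. Otherwise $w(b+1)>w(b)>a$, and $r_w(a,b)=r_w(a,b+1)-1\le r$. This proves (6).

For part 1, let $w'\in Y^s$ with $w'\ge vs$, and let $w$ be the smaller of $w'$ and $w's$. Then $w\in Y$ by (6). Also $w\ge v$ and $\ell(w)-\ell(v)\ge\ell(w')-\ell(vs)$.

For part 2, put $A=\mathcal O(Y^s_{vs})$. Let $u\in\mathcal U_{vs}(A)$ be the universal element, and put $g=u\dot v$. Left multiplication by $g$ defines a morphism
$$\mathbb P^1_A=\operatorname{Spec}A\times P_s/I\longrightarrow Y^s.$$
Let $Z\subset\mathbb P^1_A$ be the scheme-theoretic preimage of $Y$. It has three properties.

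*(a) The map $Z\to\operatorname{Spec}A$ is surjective on $k$-points.* Each line $gP_s/I\subset Y^s$ is an $I$-translate of a line $\dot wP_s/I$ with $ws>w$. It meets $Y$ by (6).

*(b) The open part $x\neq0$ of $Z$ is $Y_v$.* Use (4), together with $Y\subset Y^s$ and the right $P_s$-invariance of $\widetilde{Y^s}$. The resulting map $q:Y_v\to\operatorname{Spec}A$ is induced by the projection $\mathcal U_v\to\mathcal U_{vs}$, so it is torus-equivariant.

*(c) The subscheme $Z$ is cut out by linear forms in $x,y$.* Only conditions $H(a,b,r)$ with $b\in B(s)$ need to be imposed. By (2),
$$\wedge^jL_b=\wedge^jL_{b-1}+g(x\xi_b\pm y\xi_{b+1})\wedge\big(\wedge^{j-1}L_{b-1}\big),$$
where $L_{b-1}=g\Lambda_{b-1}$ does not depend on $x,y$. The first summand satisfies the required inclusion already, since $H(a,b-1,r)$ holds on $Y^s$. The inclusion for the second summand is the vanishing of linear forms with coefficients in $A$.

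By (c), the ideal sheaf $\mathcal J$ of $Z$ is a quotient of a sum of copies of $\mathcal O(-1)$. The functor $H^1$ is right exact on quasi-coherent sheaves on $\mathbb P^1_A$. Hence $H^1(\mathcal J)=0$, and $A\to H^0(Z,\mathcal O_Z)$ is surjective.

Now let $f\in\operatorname{Nil}(Y_v)$. It is supported at a closed point of $Z$, so it extends by zero to a nilpotent function on $Z$. This extension comes from some $f'\in A$. By (a), $f'$ vanishes at every $k$-point, so it is nilpotent. Since $q^*f'=f$, the map $q^*$ is the required surjection. ∎

## 4. Proof of Theorem 4

Call $(Y,v)$ *bad* if $Y$ is a Hodge scheme that is not reduced at $v\in W$. The nonreduced locus of a Hodge scheme is closed and $I$-stable, so bad pairs exist if the theorem fails. Assume this, and call a bad pair *minimal* if its depth is least among all bad pairs for $G$.

### Step 1. Moving minimal pairs

If $(Y,v)$ is minimal, then $\operatorname{Nil}(Y_v)$ is supported at $1$. Otherwise $Y$ would be nonreduced along the orbit of some $w>v$, and $(Y,w)$ would be a bad pair of smaller depth.

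The support of a nonzero graded ideal on a slice contains $1$, because of the contracting action. Lemmas 5 and 6 therefore give two moves for a minimal pair $(Y,v)$.

- **(I)** The pair $(Y^{-1},v^{-1})$ is minimal.
- **(R)** If $vs>v$, the pair $(Y^s,vs)$ is minimal. Every pair (weight, degree) that occurs in $\operatorname{Nil}(Y_v)$ also occurs in $\operatorname{Nil}(Y^s_{vs})$.

By combining them, we can also replace $v$ by $sv$ whenever $sv>v$.

### Step 2. Reaching a translation

Let $W_0$ be the finite Weyl group. Using left moves, make $v$ the longest element of $W_0v$. If the base alcove $\mathbf a$ lies in the Weyl chamber $C$, then $v\mathbf a$ lies in $-C$.

Each of the finitely many walls separating $\mathbf a$ from $v\mathbf a$ also separates $\mathbf a$ from any translate $\tau\mathbf a$ sufficiently deep in $-C$. For such a translation, $\ell(\tau)=\ell(v)+\ell(v^{-1}\tau)$, so moves (R) lead from $v$ to $\tau$.

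Applying (I) if necessary, we obtain a minimal pair $(Y,\tau_\mu)$ with $\mu_1>\dots>\mu_N$.

### Step 3. The weight is zero

For $u\in\mathcal U_{\tau_\lambda}$, the entries of $\tau_\lambda^{-1}u\tau_\lambda$ are polynomials in $t^{-1}$. Thus
$$u_{ii'}^{(m)}=0\quad\text{on }\mathcal U_{\tau_\lambda}\qquad\text{whenever }m<\lambda_i-\lambda_{i'}.\tag{7}$$

Choose a nonzero homogeneous element of $\operatorname{Nil}(Y_{\tau_\mu})$, of weight $\beta$ and degree $d$. We have $\ell(\tau_{M\mu})=M\ell(\tau_\mu)$ for $M\geq1$. So moves (R) give a minimal pair at $\tau_{M\mu}$ whose nilradical contains a nonzero element of the same weight and degree.

For $M>d$, equation (7) shows that this element involves no generator above the diagonal. Hence $\beta$ is a sum of negative roots, possibly empty.

The isomorphism $Y_{\tau_\mu}\cong(Y^{-1})_{\tau_{-\mu}}$ of Lemma 5 is $T$-equivariant. So $\beta$ also occurs, in some degree $d'$, in the nilradical for the minimal pair $(Y^{-1},\tau_{-\mu})$. Move this pair to $\tau_{-M\mu}$ with $M>d'$. Now (7) excludes the generators below the diagonal, so $\beta$ is a sum of positive roots.

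It follows that $\beta=0$.

Return to $(Y,\tau_\mu)$, move it to $\tau_{M\mu}$ with $M>2d$, and rename. We now have a Hodge scheme $Y$, a point $v=\tau_\mu\in Y$ with
$$\mu_i-\mu_{i+1}>2d\quad\text{for all }i,$$
and a nonzero nilpotent $f\in\mathcal O(Y_v)$ of weight $0$ and degree $d$.

### Step 4. Expressing $f$ through principal minors

Let $\Delta_j$ be the upper left $j\times j$ minor. On $G$ we have $\Delta_0=\Delta_N=1$, and on $\mathrm{Sp}_N$ we also have $\Delta_{N-j}=\Delta_j$. Write
$$\Delta_j(u)=1+\sum_{m\ge1}\Delta_j^{(m)}t^{-m}.$$

Write $f$ as a combination of monomials of weight $0$ and degree $d$ in the generators. By (7), no generator above the diagonal is needed. Since the weight is zero, none below the diagonal occurs either.

Modulo $t^{-d-1}$, the matrix $u$ is lower triangular, so $u_{ii}\equiv\Delta_i(u)/\Delta_{i-1}(u)$. Therefore $f$ is a polynomial in the $\Delta_j^{(m)}$ with $1\le j\le\rho$ and $1\le m\le d$.

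The lattice $\Lambda_a$ has basis $t^{-h_i(a)}\varepsilon_i$, where $h_i(a)=\lfloor(a-i)/N\rfloor+1$. Note that $h_i(a)-h_{i+1}(a)\in\{0,1\}$. The condition $H(a,b,r)$ implies that $\Delta_j(g)$ has a pole of order at most
$$r+h(a)[j]-h(b)[j].\tag{8}$$
For $1\le j\le\rho$, let $\kappa_j$ be the minimum of the numbers (8) over the conditions defining $Y$. For $\mathrm{Sp}_N$, include in this minimum the numbers (8) with $N-j$ in place of $j$. The minimum exists and is at least $\mu[j]$, because $\tau_\mu\in Y$.

The numbers $\kappa_j$ have two properties.

**(A)** *On the scheme $Y_v$ we have $\Delta_j^{(m)}=0$ for $m>\kappa_j-\mu[j]$.*

This follows from $\Delta_j(u\tau_\mu)=t^{-\mu[j]}\Delta_j(u)$.

**(B)** *If $\lambda\in X_*(T)$ is strictly decreasing and $\lambda[j]\le\kappa_j$ for $1\le j\le\rho$, then $\tau_\lambda\in Y$.*

Indeed, the sequence $\lambda_i+h_i(b)-h_i(a)$ is nonincreasing. So $\tau_\lambda$ satisfies $H(a,b,r)$ as soon as $\lambda[j]$ is at most (8) for every $j$. For $0<j<N$ this follows from the definition of $\kappa_j$, using $\lambda[N-j]=\lambda[j]$ for $\mathrm{Sp}_N$. For $j=0,N$ it holds because $\lambda[j]=\mu[j]$.

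Put $d_j=\min(d,\kappa_j-\mu[j])$. By (A),
$$f=\Phi\big(\Delta_j^{(m)}:1\le j\le\rho,\ 1\le m\le d_j\big)$$
for some nonzero polynomial $\Phi$ over $k$.

### Step 5. A point where $f$ does not vanish

Put $z_{j,0}=1$. Since $k$ is infinite, we can choose $z_{j,m}\in k$, for $1\le m\le d_j$, such that $\Phi(z)\neq0$ and every $z_{j,d_j}\ne0$. Put
$$D_j=\sum_{m=0}^{d_j}z_{j,m}t^{-m},\qquad P_j=t^{d_j}D_j\in k[t].$$
Then $P_j(0)\neq0$. We will construct $u\in Y_v(k)$ with $\Delta_j(u)=D_j$ for $1\le j\le\rho$.

Define $\lambda\in X_*(T)$ by $\lambda[j]=\mu[j]+d_j$. Then $|\lambda_i-\mu_i|\le d$, so $\lambda$ is strictly decreasing. By (B), $\tau_\lambda\in Y$.

Let $\phi_j:\mathrm{SL}_2\to G$ correspond to the $j$-th simple root, and put
$$\gamma=\prod_{j=1}^{\rho}\phi_j\begin{pmatrix}P_j&(P_j/P_j(0)-1)/t\\ t&P_j(0)^{-1}\end{pmatrix}\in I(k)\cap G(k[t]).$$
The minor $\Delta_j$ is left and right invariant under $\phi_i(\mathrm{SL}_2)$ for $i\ne j$. Hence $\Delta_j(\gamma)=P_j$. So $g=\gamma\tau_\lambda$ lies in $\widetilde Y(k)$, has Laurent polynomial entries, and satisfies
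$$\Delta_j(g)=t^{-\mu[j]}D_j.$$

These minors are nonzero, so $g$ has a Gauss decomposition over the field $k((t^{-1}))$:
$$g=x\,\theta\,\tau_\mu\,y,\qquad x\in U^-,\quad y\in U^+,\quad\theta\in T(k[[t^{-1}]]).$$
Here $\Delta_j(\theta)=D_j$ and $\theta\equiv1\pmod{t^{-1}}$.

Use the decompositions
$$k((t^{-1}))=tk[t]\oplus k[[t^{-1}]]=t^{-1}k[[t^{-1}]]\oplus k[t].$$
By induction on the height of roots, we can factor $x=x_1x_2$ and $y=y_2y_1$, with
$$x_1\in U^-(k[t]),\quad x_1\equiv1\ (\mathrm{mod}\ t),\qquad x_2\in U^-(k[[t^{-1}]]),$$
$$y_1\in U^+(k[t]),\qquad y_2\in U^+(k[[t^{-1}]]),\quad y_2\equiv1\ (\mathrm{mod}\ t^{-1}).$$
In particular $x_1,y_1\in I(k)$. Put
$$u=x_1^{-1}g\,y_1^{-1}\tau_\mu^{-1}=x_2\,\theta\,(\tau_\mu y_2\tau_\mu^{-1}).$$

The first expression shows that $u$ has Laurent polynomial entries and that $u\tau_\mu\in\widetilde Y(k)$. Since $\mu$ is dominant, the second shows that both $u$ and
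$$\tau_\mu^{-1}u\tau_\mu=(\tau_\mu^{-1}x_2\tau_\mu)\,\theta\,y_2$$
have entries in $k[[t^{-1}]]$ and are lower unitriangular modulo $t^{-1}$.

Thus $u\in Y_v(k)$ and $\Delta_j(u)=D_j$. Hence $f(u)=\Phi(z)\ne0$, contradicting the nilpotence of $f$. Theorem 4 follows. ∎

## 5. Schubert varieties and nilpotent orbits

The Bruhat order on $W$ is given by comparing the functions $r_w$ [BB, §§8.3–8.4]. So Theorem 4 shows that every Schubert variety in $\mathrm{Fl}$ is defined, as a scheme, by the conditions $H(a,b,r_w(a,b))$. We next treat polygon bounds.

**Corollary 7.** *Fix a type $J$ and a nonincreasing $\nu\in\mathbb Z^N$. The scheme of periodic lattice chains $(L_b)_{b\in J}$ with $\mathrm{Hdg}(L_b,\Lambda_b)\le\nu$ for all $b$ is reduced. In the symplectic case, if $\nu_i+\nu_{N+1-i}=m$, its subscheme defined by $L_b^\vee=t^mL_{-b}$ is also reduced.*

*Proof.* Reindex by $L'_{b+\nu[N]}=L_b$. In either case $L'$ is a point of $\mathrm{Fl}_{J+\nu[N]}$, and equality in exterior degree $N$ is then automatic.

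Put $r(c)=\sum_i\max(\nu_i-c,0)$. By concavity, $\nu[j]=\min_{c\in\mathbb Z}(cj+r(c))$. So the bound at $b$ is equivalent to the conditions
$$H(b+cN,\ b+\nu[N],\ r(c))\qquad(c\in\mathbb Z)$$
on $L'$. Apply Theorem 4. ∎

*Proof of Theorem 3.* Take $J=N\mathbb Z$. The schemes in the theorem are reduced by Corollary 7. By the Cartan decomposition and the dominance order, they have the same geometric points as the Schubert varieties, so they equal them.

The Finkelberg–Mirković scheme contains the Schubert variety. Its conditions include the pole bounds for the exterior powers, for $\det^{-1}$ and, for $\mathrm{GSp}_N$, for the similitude character and its inverse. It is therefore also contained in the scheme just described. ∎

**Corollary 8.** *Let $\eta_1\ge\dots\ge\eta_N\ge0$ be a partition of $N$. Over any field, the ideal of the closure of the nilpotent conjugacy class of Jordan type $\eta$ is generated by the following conditions on a matrix $x$: for each $j$, every $j\times j$ minor of $t-x$ is divisible by $t^{\eta_{N-j+1}+\dots+\eta_N}$.*

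In characteristic zero this is Weyman's theorem [We].

*Proof.* We use Lusztig's embedding [Lu]. Apply Theorem 3 with $\nu=(-\eta_N,\dots,-\eta_1)$. Restrict to the open subscheme where $\varepsilon_1,\dots,\varepsilon_N$ form an $R$-basis of $\Lambda_0/L$. There $L=(t-x)\Lambda_0$, where $x$ is the matrix of $t$ in that basis. This identifies the scheme in the corollary with an open subscheme of a reduced scheme. Its geometric points are the nilpotent matrices whose Jordan type is dominated by $\eta$. ∎

## 6. Flatness of the local models

By faithfully flat descent, we may assume that the residue field $k$ of $F_0$ is algebraically closed. Let $M$ be either local model, and let $\overline M$ be the scheme-theoretic closure of its generic fibre. We use three observations.

**(i) It suffices to show that $M_k$ is reduced and that $M(k)=\overline M(k)$.** These two facts give $\overline M_k=M_k$. If $\varpi$ is a uniformiser of the base, the ideal $\mathcal T$ of $\varpi$-power torsion then lies in $\varpi\mathcal O_M$. Hence $\mathcal T=\varpi\mathcal T$, and so $\mathcal T=0$.

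The generic fibre is geometrically a product of Grassmannians or of Lagrangian Grassmannians. Since it is smooth and the special fibre is reduced, normality follows from Serre's criterion.

**(ii) The special fibre consists of lattice chains.** Identify $\mathcal O_F\otimes k=k[t]/(t^e)$ and $\Lambda_b^F\otimes k=\Lambda_b/t^e\Lambda_b$. Taking preimages turns a filtration over a $k$-algebra into a periodic chain of lattices with $t^e\Lambda_b\subset L_b\subset\Lambda_b$.

**(iii) The set $\overline M(k)$ is a union of orbits.** Let $\mathcal P$ be the stabiliser of $(\Lambda_b)_{b\in J}$ in $\mathrm{Sp}_N(k((t)))$ or $\mathrm{GL}_N(k((t)))$. It is generated by diagonal matrices and root elements. Lift the coefficients of such a generator and replace $t$ by $\pi$. This gives an automorphism of $(\Lambda_b^F)$ with the same action on $M_k$. Hence $\mathcal P$ preserves $\overline M(k)$.

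### Proof of Theorem 1

The form $\operatorname{Tr}(\delta xy)$ on $\mathcal O_F$ is perfect. So an $\mathcal O_F\otimes R$-submodule has the same orthogonal for $\operatorname{Tr}(\delta\{\,,\})$ as for $\{\,,\}$. On the special fibre, the duality condition therefore reads
$$L_{-b}=t^eL_b^\vee.$$
Given this, the inclusion $t^e\Lambda_b\subset L_b$ follows from $L_{-b}\subset\Lambda_{-b}$.

After reindexing by $L'_{b-en}=L_b$, the scheme $M_k$ is thus the Hodge scheme in the symplectic flag variety $\mathrm{Fl}_{J-en}$ defined by
$$H(b,\ b-en,\ 0)\qquad(b\in J).$$
It is reduced by Theorem 4.

It remains to prove that $M(k)=\overline M(k)$. This is the topological flatness of [G2]. We include a short proof that works in every residue characteristic.

Each $I$-orbit in $M_k$ contains the image of some $w'\in W$, which we choose minimal in its right coset. Put $w(a)=w'(a-en)$. Then
$$w(a)+w(1-a)=1-eN,$$
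and $w$ is increasing on $(b,b']$ for consecutive elements $b<b'$ of $J$. The inclusions in (ii) give $w(b')\le b'$ and $w(b+1)\ge b+1-eN$. Hence
$$a-eN\le w(a)\le a\qquad\text{for all }a\in\mathbb Z.\tag{9}$$
Conversely, every $w'$ satisfying (9) gives a point of $M_k$. By (iii), and since $\overline M$ is closed, it suffices to lift the Bruhat-maximal elements of this finite set.

Let $w'$ be maximal, and put $S=\{a:a-eN<w(a)<a\}$. This set is $N$-periodic and stable under $a\mapsto1-a$. It is stable under $w$, because $w$ preserves every residue class outside $S$.

Suppose that $S\ne\emptyset$. Then $S$ contains at least two residue classes, so its consecutive elements are incongruent modulo $N$. Since $w(a+N)>w(a)$, there are consecutive elements $a<c$ of $S$ with $w(a)<w(c)$.

Let $\sigma$ be the reflection exchanging $a$ with $c$, and $1-c$ with $1-a$, extended periodically. We have $w(c)\in S$ and $w(c)<c$, so $w(c)\le a$. We have $w(a)+eN\in S$ and $w(a)+eN>a$, so $w(a)\ge c-eN$. Thus
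$$c-eN\le w(a)<w(c)\le a,$$
and $w\sigma$ satisfies (9). As $w(a)<w(c)$, it corresponds to an element larger than $w'$. This contradicts maximality.

So $w(a)\in\{a,a-eN\}$ for all $a$. The $\varepsilon_i$ with $w(i)=i$ span a Lagrangian subspace $V\subset F^N$. The filtration $\mathcal F_b=V\cap\Lambda_b^F$ is an $\mathcal O_{F_0}$-point lifting $w'$. By (i), the theorem follows. ∎

### Proof of Theorem 2

Condition (1) is closed, because the polynomials on its right side are monic. For $j=0$ it fixes the characteristic polynomial of $\pi$ on $Q_b$.

Over a $K$-algebra, $Q_b$ is the direct sum of its $\varphi$-eigenspaces. The condition for $j=0$ says that these have ranks $r_\varphi$, and the other conditions are then automatic. So $M$ has the same generic fibre as the Rapoport–Zink model.

Put
$$q_j=\sum_\varphi\max(r_\varphi-j,0),\qquad \nu_i=-\#\{\varphi:r_\varphi>N-i\}.$$
Then $\nu$ is nonincreasing and $\nu[j]=-q_{N-j}$.

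On the special fibre, compute the Fitting ideals from the presentation $L_b\to\Lambda_b\to Q_b\to0$. Condition (1) becomes
$$\wedge^{N-j}L_b\subset t^{q_j}\wedge^{N-j}\Lambda_b,$$
with equality for $j=0$. This is the condition $\mathrm{Hdg}(L_b,\Lambda_b)\le\nu$.

Conversely, this bound gives $L_b\subset\Lambda_b$. By Cramer's rule it also gives $t^e\Lambda_b\subset L_b$, since $q_0-q_1\le e$. So $M_k$ is the reduced scheme of Corollary 7.

We now use the vertexwise admissibility theorem for $\mathrm{GL}_N$ ([HN], [G2]; see [HH] for general groups). It states that the set of chains with $\mathrm{Hdg}(L_b,\Lambda_b)\le\nu$ for all $b\in J$ is the union of the closures of the $\mathcal P$-orbits of the chains $(\tau_{\nu'}\Lambda_b)$, where $\nu'$ runs over the permutations of $\nu$. By (iii), it suffices to lift these chains.

Put
$$p_i(X)=\prod_{r_\varphi>N-i}(X-\varphi(\pi)),\qquad \mathcal F_b=\bigoplus_i p_i(\pi\otimes1)\big((\Lambda_b^F\cap F\varepsilon_i)\otimes\mathcal O_K\big).$$
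The quotient is $\bigoplus_i\mathcal O_K[X]/(p_i)$. Since $p_1\mid p_2\mid\dots\mid p_N$, its $j$-th Fitting ideal is $(p_1\cdots p_{N-j})$, which is the right side of (1).

This filtration is therefore an $\mathcal O_K$-point of $M$ lifting $(\tau_\nu\Lambda_b)$. Permuting the $p_i$ lifts the other chains. By (i), the theorem follows. ∎
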